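# Global well-posedness in the energy space for a three-dimensional ideal fluid beneath an undamped elastic plate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a three-dimensional irrotational Euler flow of infinite depth whose free surface is an elastic plate with mass. We prove global well-posedness for arbitrary data in the energy space, with or without structural damping. The flow is Lipschitz on bounded sets. Smooth data stay smooth for all time, and their Sobolev norms grow at most exponentially.

## 1. Introduction

An ideal fluid with velocity $\nabla_{x,y}\Psi$ fills $\Omega(t)=\{(x,y)\in\mathbb R^2\times\mathbb R:y<\eta(t,x)\}$ and is subject to gravity. Its pressure $P$ drives a plate:
$$\eta_{tt}-\gamma\Delta\eta_t+\Delta^2\eta=P|_{y=\eta},\qquad\gamma\ge0 .$$
Let $\psi=\Psi|_{y=\eta}$, let $G(\eta)$ be the Dirichlet–Neumann operator, and put $h=G(\eta)\psi$ and $u=\psi+h$. As in [AKT, ASY, WY], the Euler–plate system becomes an equation for $Z=(\eta,u)$:
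$$\eta_t=h,\qquad u_t+(\Delta^2+1)\eta+N=\gamma\Delta h,\qquad N=\frac{|\nabla\psi|^2}2-\frac{(h+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}.\tag{1.1}$$
Its energy is
$$E(Z)=\frac12\int_{\mathbb R^2}\big(\eta^2+|\Delta\eta|^2+h^2\big)+\frac12\int_\Omega|\nabla_{x,y}\Psi|^2 .$$

### Previous results

For a **two-dimensional** fluid there are three large-data global results.

- Alazard, Kukavica and Tuffaha [AKT] constructed periodic weak solutions for $\gamma=0$.
- Alazard, Shao and Yang [ASY] proved well-posedness in $H^2(\mathbb R)\times L^2(\mathbb R)$ for $\gamma=0$, with a continuous flow and propagation of regularity.
- Wang and Yang [WY] proved well-posedness for $\gamma>0$ in the full energy space, where $u$ need not lie in $L^2$.

For a **three-dimensional** fluid, local existence in a periodic channel, with vorticity allowed, is due to Kukavica and Tuffaha [KT]; see also [AyKT, BKMT]. To my knowledge, no large-data global result was known, even for weak solutions or with damping. A remark after the main theorem of [AKT] notes that their construction would extend to three dimensions if $\Delta^2$ were replaced by the unphysical $\Delta^{2+\varepsilon}$.

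### The new result

Let $\theta(\xi)=(|\xi|/(1+|\xi|))^{1/2}$. Let $\mathcal H^s$ be the completion of the real Schwartz pairs in the norm
$$\|Z\|_{\mathcal H^s}^2=\|\eta\|_{H^{s+2}}^2+\|\theta(D)u\|_{H^s}^2 .$$
Then $\mathcal H^0$ is the energy space (Lemma 3.1), and it contains $H^2\times L^2$. Its elements are functions, since $\dot H^{1/2}(\mathbb R^2)\subset L^4$. Write $B^s=B^s_{4,2}(\mathbb R^2)$ for the Besov space and $\mathcal B^s=B^{s+2}\times B^s$.

A *solution* on an interval $I$ is a distributional solution of (1.1) in
$$C(I;\mathcal H^0)\cap L^4_{\rm loc}(I;\mathcal B^0).$$
In this class the surface is Lipschitz for almost every $t$, and Section 3 shows that $h,N\in L^1_{\rm loc}(I;L^2)$.

**Theorem.** *Let $\gamma\ge0$. For every $Z_0\in\mathcal H^0$, system (1.1) has a unique solution on $[0,\infty)$ with $Z(0)=Z_0$. If $\|Z_0\|_{\mathcal H^0}\le M$, the following hold with constants depending only on $M$, $\gamma$ and $s$.*

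1. *For all $t\ge0$,*
$$\|Z(t)\|_{\mathcal H^0}+\|\nabla^2\eta\|_{L^4([t,t+1]\times\mathbb R^2)}\le C .$$
*If $\gamma=0$, the energy is constant outside a null set of times.*
2. *If $Z'$ is another solution with $\|Z_0'\|_{\mathcal H^0}\le M$, then*
$$\|Z(t)-Z'(t)\|_{\mathcal H^0}\le Ce^{Ct}\|Z_0-Z_0'\|_{\mathcal H^0}.$$
3. *For $s>0$, the solution map is continuous from $\mathcal H^s$ to $C([0,T];\mathcal H^s)$ for every $T$, and*
$$\|Z(t)\|_{\mathcal H^s}\le Ce^{Ct}(1+\|Z_0\|_{\mathcal H^s}).$$

*In particular, all data in $\bigcap_s\mathcal H^s$ produce global smooth solutions.*

For $\gamma=0$, time reversal gives the same result for $t\le0$. The proof uses dispersion on $\mathbb R^2$, and it does not cover periodic or rotational flows.

### Method

The unknown $u$ and the view of (1.1) as a Schrödinger equation come from [ASY]. Two new obstacles appear in three dimensions.

First, the energy does not bound the slope, because $H^2(\mathbb R^2)\not\subset W^{1,\infty}$. We prove a paralinearization, in the spirit of [AM], whose constants are polynomial in the slope and whose remainder is bilinear in $L^4$ norms. The slope then costs only a logarithm of a Strichartz norm.

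Second, the principal symbol of $G(\eta)$ is no longer $|\xi|$. It is $\ell(\nabla\eta,\xi)$, where
$$\ell(q,\xi)=\big((1+|q|^2)|\xi|^2-(q\cdot\xi)^2\big)^{1/2}.$$
The Schrödinger equation therefore contains a first-order term with large, rough coefficients. Since $\ell$ is real, a positive commutator gives local smoothing without smallness. Since $\ell$ is even in $q$, the variable part of this term is quadratic in the slope, so a maximal function estimate puts it in the dual smoothing space. This pairing of smoothing and maximal estimates goes back to [KPV], and we use the directional norms of [IK]. The outcome is a Strichartz bound on a time interval that depends only on the energy.

## 2. Notation and kernel estimates

We write $\|\cdot\|_\alpha$ for the $L^\alpha(\mathbb R^2)$ norm and $\langle f,g\rangle=\int f\cdot\bar g$. The letters $\lambda,\mu\ge1$ denote dyadic numbers. The cutoff $P_{\le\lambda}$ has a smooth radial symbol with values in $[0,1]$, equal to $1$ for $|\xi|\le\lambda$ and to $0$ for $|\xi|\ge2\lambda$. Put $P_1=P_{\le1}$ and $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$, and
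$$g_\lambda=P_\lambda g,\qquad g_{\ll\lambda}=\sum_{\mu\le\lambda/64}g_\mu,\qquad g_{\sim\lambda}=\sum_{\lambda/64\le\mu\le64\lambda}g_\mu .$$
Thus $\|g\|_{B^s}=\|\lambda^sg_\lambda\|_{\ell^2L^4}$, $H^{s+1/2}\subset B^s$, and $B^0\subset L^4$.

We freely use Bernstein's inequality and the standard paraproduct and composition estimates [BCD, Chapter 2]. In particular, let $F$ be smooth with polynomially bounded derivatives and $F(0)=0$, and let $L\ge1+\|p\|_\infty+\|p'\|_\infty$. For $s>0$,
$$\begin{aligned}\|F(p)\|_{B^s}&\lesssim L^C\|p\|_{B^s},\\ \|F(p)-F(p')\|_{B^1}&\lesssim L^C\big(\|p-p'\|_{B^1}+\|p-p'\|_\infty\|(p,p')\|_{B^1}\big).\end{aligned}\tag{2.1}$$
The first bound also holds in $H^s$. The polynomial dependence on $L$ follows by applying the usual estimates to $F(L\,\cdot)$ and $p/L$.

A *symbol of order $m$ at frequency $\lambda\ge8$* is a function $\sigma(q,\xi)$, $q\in\mathbb R^2$, supported in $\lambda/4\le|\xi|\le4\lambda$, such that
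$$|\partial_q^j\partial_\xi^k\sigma|\le C_{jk}\langle q\rangle^{C_{jk}}\lambda^{m-|k|}.$$
Its inverse Fourier transform $k(q,y)$ satisfies
$$|\partial_q^jk(q,y)|\lesssim\langle q\rangle^C\lambda^m\kappa_\lambda(y)\quad(|j|\le2),\qquad\kappa_\lambda(y):=\lambda^2\langle\lambda y\rangle^{-10}.\tag{2.2}$$
For a bounded function $q(x)$, define
$$\sigma[q]g(x)=\int k(q(x),y)\,g(x-y)\,dy .$$

**Lemma 2.1.** *Let $L\ge1+\|q\|_\infty+\|q'\|_\infty$, and let $(\alpha_1,\alpha_2)$ be $(4,4)$ or $(\infty,2)$. Then $\sigma[q]$ has norm $\lesssim L^C\lambda^m$ on every $L^\alpha$, and*
$$\|(\sigma[q]-\sigma[q'])g\|_2\lesssim L^C\lambda^m\|q-q'\|_{\alpha_1}\|g\|_{\alpha_2}.$$
*If $\sigma$ is real, then*
$$\|(\sigma[q]-\sigma[q]^*)g\|_2\lesssim L^C\lambda^{m-1}\|\nabla q\|_{\alpha_1}\|g\|_{\alpha_2}.$$

*Proof.* Use (2.2) with the inequalities of Minkowski and Hölder. For the last claim, note that $\sigma[q]^*g(x)=\int k(q(x-y),y)g(x-y)\,dy$ and $\|q(\cdot-y)-q\|_{\alpha_1}\le|y|\|\nabla q\|_{\alpha_1}$. ∎

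**Lemma 2.2.** *Suppose that $|k(x,y)|\le\kappa_\lambda(y)$ and that each $k(x,\cdot)$ has spectrum in $\lambda/4\le|\xi|\le4\lambda$. Put*
$$T(a,g)(x)=\int k(x,y)\big(a(x-y)-a(x)\big)g(x-y)\,dy .$$
*Then*
$$\lambda\|T\|_2+\lambda^{1/2}\|T\|_4\lesssim\lambda\|a_{\sim\lambda}\|_4\|g_{\ll\lambda}\|_4+\|\nabla a\|_4\sum_{\mu>\lambda/64}\frac\lambda\mu\|g_\mu\|_4,\tag{2.3}$$
$$\lambda\|T\|_2\lesssim\lambda\|a_{\sim\lambda}\|_2\|g\|_\infty+\|\nabla a\|_\infty\sum_{\mu>\lambda/64}\frac\lambda\mu\|g_\mu\|_2 .\tag{2.4}$$

*Proof.* Consider first $g_{\ll\lambda}$, and $g_\mu$ with $\mu>64\lambda$. By the spectral assumption the term containing $a(x)$ vanishes. In the other term, $a$ can be replaced by $a_{\sim\lambda}$ and $a_{\sim\mu}$ respectively. Convolution with $\kappa_\lambda$ is bounded on $L^2$ and has norm $\lesssim\lambda^{1/2}$ from $L^2$ to $L^4$. Now use Hölder's inequality and $\|a_{\sim\mu}\|_\alpha\lesssim\mu^{-1}\|\nabla a\|_\alpha$.

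For the remaining $\mu$, the $L^2$ bounds follow from $\|a(\cdot-y)-a\|_\alpha\le|y|\|\nabla a\|_\alpha$. The $L^4$ bound follows from Morrey's inequality $|a(x-y)-a(x)|\lesssim|y|^{1/2}\|\nabla a\|_4$. ∎

## 3. Elliptic estimates

A *state* is an element of $\mathcal H^0\cap\mathcal B^0$. It is *smooth* if it lies in every $\mathcal H^s$. For a state, $p=\nabla\eta$ is bounded, and we put $L=1+\|p\|_\infty$.

Flatten the domain to $\Pi=\mathbb R^2\times(-\infty,0)$ by $\Phi(x,z)=\Psi(x,z+\eta(x))$. The velocity becomes
$$\nabla^p\Phi=(V,\beta):=(\nabla\Phi-p\,\partial_z\Phi,\ \partial_z\Phi).$$
Let $\mathcal V$ be the Hilbert space of functions with gradient in $L^2(\Pi)$ and trace in $L^2$, and let $\Phi_0=e^{z|D|}P_1u$. Given a state, $\Phi$ is the unique minimizer in $\Phi_0+\mathcal V$ of
$$\|u-\Phi(0)\|_2^2+\|\nabla^p\Phi\|_{L^2(\Pi)}^2 .\tag{3.1}$$
With $\psi=\Phi(0)$ and $h=u-\psi$, the Euler–Lagrange equation is
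$$\int_\Pi\nabla^p\Phi\cdot\nabla^p\varphi=\langle h,\varphi(0)\rangle\qquad(\varphi\in\mathcal V).\tag{3.2}$$
This says that $h=G(\eta)\psi$. The minimum of (3.1) is twice the kinetic energy. For smooth states, standard elliptic regularity gives $\nabla_{x,z}\Phi\in H^\infty(\Pi)$, with smooth dependence on the state.

Following [AAM], we use the first-order unknown $f=(\nabla\Phi,H)$, where $H=\beta-p\cdot V$. Then $f(0)=(\nabla\psi,h)$ and $(V,\beta)=\Gamma(p)f$, where
$$\Gamma(q)=\begin{pmatrix}I&q\\-q^T&1\end{pmatrix}^{-1}.$$
The Laplace equation becomes
$$\partial_zf=\mathcal D\,\Gamma(p)f,\qquad\mathcal D(V,\beta)=(\nabla\beta,-\operatorname{div}V).\tag{3.3}$$
The operator $\mathcal D$ is symmetric. For $F\in\mathbb C^3$ we have $\operatorname{Re}(F\cdot\overline{\Gamma F})=|\Gamma F|^2$ and $|F|\le L|\Gamma F|$. Write $\|g\|_{\infty,\alpha}=\sup_{z\le0}\|g(z)\|_\alpha$.

**Lemma 3.1.** *For smooth states the following hold.*

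(a) *$E(Z)\le C(\|Z\|_{\mathcal H^0})$ and $\|Z\|_{\mathcal H^0}\le C(E(Z))$, with no dependence on $L$.*

(b) *$\|f\|_{\infty,2}\lesssim L^3\|h\|_2$.*

(c) *Smooth solutions satisfy $dE/dt=-\gamma\|\nabla h\|_2^2$.*

*Proof.* The Rellich field $\Psi_y\nabla_{x,y}\Psi-\frac12|\nabla_{x,y}\Psi|^2e_y$ is divergence free. Integrating this fact in the vertical direction gives, as in [AKT],
$$N=\tfrac12(|V|^2+\beta^2)\big|_{z=0}-\beta(0)h=\operatorname{div}\int_{-\infty}^0\beta V\,dz .\tag{3.4}$$
Hence $\int N=0$, and therefore
$$\|(V,\beta)(0)\|_2\le2\|h\|_2 .\tag{3.5}$$
See [AA] for slope-independent inequalities of this kind.

(a) Use $\Phi_0$ as a competitor in (3.1). Since $\|p\,\partial_z\Phi_0(z)\|_2\lesssim\|p\|_2\|\partial_z\Phi_0(z)\|_2$, the first bound follows.

For the second, recall that $u=\psi+h$ and $\nabla\Phi=V+p\beta$. By (3.5) and Bernstein's inequality,
$$\|\psi_\lambda\|_2\lesssim\lambda^{-1/2}(1+\|p\|_4)\|h\|_2\qquad(\lambda\ge2).$$
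The trace inequality gives
$$\|P_1\psi\|_{\dot H^{1/2}}\lesssim\|\nabla_{x,z}P_1\Phi\|_{L^2(\Pi)}\lesssim(1+\|p\|_2)\|\nabla^p\Phi\|_{L^2(\Pi)}.$$

(b) Suppose $(i\tau-\mathcal D\Gamma)F=g$ with $F\in H^1$ and $\tau$ real. Pairing with $\Gamma F$ and taking imaginary parts gives $|\tau|\|F\|_2\le L\|g\|_2$.

By (3.3), the function $F(\tau)=\int_{-\infty}^0e^{-i\tau z}f\,dz$ satisfies
$$(i\tau-\mathcal D\Gamma)F(\tau)=-f(0),\qquad(i\tau-\mathcal D\Gamma)(F(\tau)-F(\tau'))=-i(\tau-\tau')F(\tau').$$
So $F$ is locally Lipschitz away from $0$, and
$$|\tau|\|F\|_2+\tau^2\|\partial_\tau F\|_2\lesssim L^2\|f(0)\|_2 .$$
Fourier inversion for the odd extension of $f$ gives $f(z)=\frac i\pi\int\sin(\tau z)F(\tau)\,d\tau$. Use $|\sin\tau z|\le|\tau z|$ where $|\tau z|\le1$, and integrate by parts elsewhere. This gives $\|f(z)\|_2\lesssim L^2\|f(0)\|_2$. Now apply (3.5).

(c) Differentiate the minimum of (3.1) in time. By (3.2) and (3.4), the kinetic energy has derivative
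$$\langle h,u_t\rangle-\int_\Pi\beta V\cdot\nabla h=\langle h,u_t+N\rangle .$$
Add the derivative of the potential energy and use (1.1). ∎

**Conventions.** Through Section 6, all states have energy at most a fixed number $E_0$, and constants may depend on $E_0$, $\gamma$ and $s$. Put
$$A_s=1+\|Z\|_{\mathcal B^s},\qquad A=A_0 .$$
We write $X\lessapprox Y$ for $X\le C(\log2A)^CY$. Since $\|p_\lambda\|_\infty\lesssim\min(1,\lambda^{-1/2}A)$,
$$L\lesssim\log2A .\tag{3.6}$$
Also $A\lesssim\mu^{1/2}+\mu^{-s}A_s$ for every $\mu$, so
$$A^{2s+1}\lesssim A_s .\tag{3.7}$$

Fix a smooth homogeneous partition of unity $\vartheta_e(\xi)$, indexed by $e\in\{\pm e_1,\pm e_2\}$, with $\xi\cdot e\ge|\xi|/2$ on the support of $\vartheta_e$. For $\lambda\ge8$ put $Q=P_\lambda\vartheta_e(D)$. Norms in $\ell^2$ of quantities indexed by $Q$ run over $(\lambda,e)$.

Let $\chi(\xi)$ be a real symbol of order $0$, equal to $1$ on the support of $Q$ and supported in $\xi\cdot e\ge|\xi|/4$. From now on,
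$$r(q,\xi)=\frac{\chi(\xi)}{1+\ell(q,\xi)},\qquad\sigma=|\xi|^2r .$$
These symbols are real, even in $q$, and of orders $-1$ and $1$. Define
$$q_\lambda=\sum_{\mu<\lambda}p_\mu,\qquad\rho_Q=-\Delta Q\psi-\sigma[q_\lambda]Qu,\qquad[f]_s=\big\|\lambda^s\|f_\lambda\|_{\infty,4}\big\|_{\ell^2}.$$

**Proposition 3.2.** *Let $Z,Z'$ be smooth states.*

(a) *For $s\ge0$,*
$$[f]_s\lessapprox A_s,\qquad\|\lambda^s\rho_Q\|_{\ell^2L^2}+\|N\|_{H^s}\lessapprox AA_s .$$

(b) *Write $\delta$ for the difference of corresponding quantities. Replace $A$ and $L$ by their sums over the two states, and put $d=\|\delta Z\|_{\mathcal B^0}+A\|\delta Z\|_{\mathcal H^0}$. Then*
$$\|\delta h\|_2\lessapprox d/A,\qquad[\delta f]_0\lessapprox Ad,\qquad\|\delta\rho_Q\|_{\ell^2L^2}+\|\delta N\|_2\lessapprox A^2d .$$

(c) *If $s\ge2$ and $\|Z\|_{\mathcal H^2}\le K$, then*
$$\|\lambda^s\rho_Q\|_{\ell^2L^2}+\|N\|_{H^s}+\|f(0)\|_{H^s}\le C_{K,s}(1+\|Z\|_{\mathcal H^s}).$$

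*Proof.* **Step 1: freezing the slope.** Fix a constant $q\in\mathbb R^2$ and put $g=(g',g_3)=(\Gamma(p)-\Gamma(q))f$. By (3.3), the functions $U_\pm=\ell\hat\Phi\pm\hat H$ satisfy
$$\partial_zU_\pm=\nu_\pm U_\pm+g_\pm,\qquad\nu_\pm=\frac{iq\cdot\xi\pm\ell}{1+|q|^2},\qquad g_\pm=\ell\hat g_3\mp i\xi\cdot\hat g' .$$
Therefore
$$U_-(z)=\int_{-\infty}^ze^{\nu_-(z-z')}g_-\,dz',\qquad U_+(z)=e^{\nu_+z}U_+(0)-\int_z^0e^{\nu_+(z-z')}g_+\,dz' .$$
The relation $u=\psi+h$ gives
$$\hat\psi=\frac{\hat u+U_-(0)}{1+\ell},\qquad U_+(0)=2\ell\hat\psi-U_-(0).$$

These identities hold for every $q$. Localize them in frequency, invert the Fourier transform at a point $x$, and then choose $q=p(x)$. With $a=\Gamma(p)-I$, we obtain the exact formulas
$$\begin{aligned}f_\lambda(z)&=b_z[p]u_\lambda+\int_{-\infty}^0T_{z,z'}(a,f(z'))\,dz',\\-\Delta Q\psi&=\sigma[p]Qu+\int_{-\infty}^0\widetilde T_{z'}(a,f(z'))\,dz' .\end{aligned}\tag{3.8}$$
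Here $b_z$ is a symbol of order $0$, uniformly in $z$. The operators $T_{z,z'}$ and $\widetilde T_{z'}$ have the form in Lemma 2.2, with kernels $k(p(x),y)$. For $|q|\le L$ we have $\pm\operatorname{Re}\nu_\pm\gtrsim\lambda/L^2$. So these two kernels, and their first $q$-derivatives, are bounded respectively by
$$CL^C\lambda e^{-c\lambda|z-z'|/L^2}\kappa_\lambda(y)\quad\text{and}\quad CL^C\lambda^2e^{-c\lambda|z'|/L^2}\kappa_\lambda(y).$$

Define
$$\Theta_\lambda(a,f)=\lambda\|a_{\sim\lambda}\|_4\|f_{\ll\lambda}\|_{\infty,4}+\|\nabla a\|_4\sum_{\mu>\lambda/64}\frac\lambda\mu\|f_\mu\|_{\infty,4}.$$
Young's inequality for sequences gives, for $s\ge0$,
$$\|\lambda^s\Theta_\lambda(a,f)\|_{\ell^2}\lesssim\|a\|_{B^{s+1}}[f]_0+\|a\|_{B^1}[f]_s .\tag{3.9}$$
By (2.1), $\|a\|_{B^{s+1}}\lesssim L^CA_s$. Applying (2.3) in (3.8) yields
$$\begin{aligned}\|f_\lambda\|_{\infty,4}&\lesssim L^C\big(\|u_\lambda\|_4+\lambda^{-1/2}\Theta_\lambda\big),\\ \|f_\lambda\|_{\infty,2}&\lesssim L^C\big(\|u_\lambda\|_2+\lambda^{-1}\Theta_\lambda\big),\\ \|\rho_Q\|_2&\lesssim L^C\big(A\|u_\lambda\|_4+\Theta_\lambda\big).\end{aligned}\tag{3.10}$$
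In the last line we replaced $\sigma[p]$ by $\sigma[q_\lambda]$, using Lemma 2.1 and $\|p-q_\lambda\|_4\lesssim A/\lambda$.

**Step 2: proof of (a).** By Lemma 3.1(b), both $\|f_\lambda\|_{\infty,4}$ and $\|f_{\ll\lambda}\|_{\infty,4}$ are $\lesssim L^3\lambda^{1/2}$. Hence (3.10) gives
$$\|f_\lambda\|_{\infty,4}\lesssim L^C\Big(\|u_\lambda\|_4+\lambda\|a_{\sim\lambda}\|_4+\lambda^{-1/2}A\sum_{\mu>\lambda/64}\frac\lambda\mu\|f_\mu\|_{\infty,4}\Big).$$
Use this for $\lambda\ge\Lambda:=(C_1L^{C_1}A)^2$, with $C_1$ large, and use the bound $L^3\lambda^{1/2}$ for $\lambda<\Lambda$. Then
$$[f]_s\le CL^C(A_s+\Lambda^{s+1/2})+\tfrac12[f]_s .$$
By (3.6) and (3.7), $[f]_s\lessapprox A_s$. The bound for $\rho_Q$ now follows from (3.9) and (3.10).

The function $N$ is a sum of terms $(c+F(p))g$, where $c$ is constant, $F$ is as in (2.1), and $g=f_j(0)f_k(0)$. We have
$$\|g\|_{H^s}\lesssim[f]_0[f]_s,\qquad\|g\|_{4/3}\le\|f(0)\|_2\|f(0)\|_4\lessapprox A .$$
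This settles $s=0$. For $s>0$, the paraproduct decomposition and $\|P_{\le\lambda}g\|_4\lesssim\lambda\|g\|_{4/3}$ give
$$\|F(p)g\|_{H^s}\lesssim\|F(p)\|_\infty\|g\|_{H^s}+\|F(p)\|_{B^{s+1}}\|g\|_{4/3}\lessapprox AA_s .$$

**Step 3: proof of (b).** Splitting $\delta p$ at frequency $A^2$ gives $\|\delta p\|_\infty\lessapprox d/A$. Then (2.1) gives $\|\delta a\|_{B^1}\lessapprox d$.

Subtract the two equations (3.2) and test with $\delta(\Phi-\Phi_0)$, whose trace is $(1-P_1)\delta u-\delta h$. This gives
$$\|\delta h\|_2+\|\nabla_{x,z}\delta\Phi\|_{L^2(\Pi)}\lesssim L^C\big(\|\delta Z\|_{\mathcal H^0}+\|\delta p\|_\infty\big)\lessapprox d/A .\tag{3.11}$$
The same bound follows for $\delta f$ and $\delta(\Gamma f)$ in $L^2(\Pi)$. By (3.3) and Bernstein's inequality,
$$\|\delta f_\lambda\|_{\infty,4}^2\lesssim\lambda\|\delta f_\lambda\|_{L^2(\Pi)}\|\partial_z\delta f_\lambda\|_{L^2(\Pi)}\lessapprox\lambda^2(d/A)^2 .$$
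So the frequencies $\lambda<\Lambda$ contribute $\lessapprox Ad$ to $[\delta f]_0$.

For $\lambda\ge\Lambda$, subtract the two versions of (3.8). The difference falls on $u$, on a kernel, on $a$, or on $f$. Thus
$$\begin{aligned}\|\delta f_\lambda\|_{\infty,4}\lesssim L^C\Big(&\|\delta u_\lambda\|_4+\|\delta p\|_\infty\|u_\lambda\|_4\\&+\lambda^{-1/2}\big\{\|\delta p\|_\infty\Theta_\lambda(a,f)+\Theta_\lambda(\delta a,f)+\Theta_\lambda(a',\delta f)\big\}\Big).\end{aligned}$$
Take the $\ell^2$ norm and use (3.9). If $C_1$ is large, the last term contributes at most $\frac12[\delta f]_0$. The others contribute $\lessapprox d$. Hence $[\delta f]_0\lessapprox Ad$, and the $\ell^2$ norm of the expression in braces is $\lessapprox A^2d$.

Up to a factor $L^C$, the same expression bounds the $L^2$ norm of the difference of the $\widetilde T$ terms in (3.8). The rest of $\rho_Q$ is
$$(\sigma[p]-\sigma[q_\lambda])Qu=(p-q_\lambda)\cdot\int_0^1(\partial_q\sigma)[q_\lambda+\tau(p-q_\lambda)]Qu\,d\tau .$$
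By (2.2), the $L^2$ norm of its difference is
$$\lessapprox\big(\|\nabla\delta p\|_4+A\|\delta p\|_\infty\big)\|u_\lambda\|_4+A\|\delta u_\lambda\|_4,$$
which is $\lessapprox Ad$ in $\ell^2$. Finally,
$$\|\delta N\|_2\lessapprox A[\delta f]_0+A^2\|\delta p\|_\infty\lessapprox A^2d .$$

**Step 4: proof of (c).** Here $A_1$, $\|\nabla p\|_\infty$ and $\|f\|_{\infty,\infty}\lesssim[f]_1$ are bounded in terms of $K$. Use the second line of (3.10), then (3.9) with index $s-1$, and then $A_{s-1}\lesssim1+\|Z\|_{\mathcal H^s}$. We obtain
$$\big\|\lambda^s\|f_\lambda\|_{\infty,2}\big\|_{\ell^2}\le C_{K,s}(1+\|Z\|_{\mathcal H^s}).$$
This bounds $f(0)$, and the usual product estimates then bound $N$. For $\rho_Q$, apply (2.4) in (3.8), and apply Lemma 2.1 with $\|p-q_\lambda\|_\infty\le C_K/\lambda$. ∎

Estimate (3.11) holds for arbitrary states, so $h$ and $E$ are continuous on $\mathcal H^0\cap\mathcal B^0$. Approximating $Z$ by $P_{\le n}Z$ and using (b), we see that $(\nabla\psi,h)\in L^4$ and $N\in L^2$ for every state. The same approximation shows that **Lemma 3.1(a), Proposition 3.2(b), and Proposition 3.2(a) with $s=0$ hold for all states.**

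## 4. Estimates for the flat equation

We work on $[0,T]\times\mathbb R^2$ with $T\le1$, and fix $(\lambda,e)$. The norm $L_e^{\alpha_1}L^{\alpha_2}$ is the $L^{\alpha_1}$ norm in $x\cdot e$ of the $L^{\alpha_2}$ norm in time and the other space variable. Define
$$\|g\|_{\rm ls}=\lambda^{1/2}\|g\|_{L_e^\infty L^2},\qquad\|g\|_{\rm ls^*}=\lambda^{-1/2}\|g\|_{L_e^1L^2},\qquad\|g\|_{\max}=\sum_{j=1}^2\|g\|_{L^2_{e_j}L^\infty}.$$
Bernstein's inequality in one variable gives
$$\|\chi(D)g\|_{L^2L^2}\lesssim\lambda\|g\|_{\rm ls^*},\qquad\|g_\lambda\|_{\max}\lesssim\lambda^{1/2}\big(\|g_\lambda(0)\|_2+\|\partial_tg_\lambda\|_{L^1L^2}\big).\tag{4.1}$$
Let $\omega(\xi)=|\xi|^2\theta(\xi)$.

**Lemma 4.1.** *Let $\lambda$ be large. If $U$ has spectrum in $\operatorname{supp}\chi$ and $U_t\pm i\omega(D)U=\chi(D)(F+\Xi)$, then*
$$\|U\|_{L^4L^4}+\lambda^{-2/3}\|U\|_{\max}\lesssim\|U(0)\|_2+\|F\|_{L^1L^2}+\|\Xi\|_{\rm ls^*}.$$

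*Proof.* We treat the plus sign. For $g$ with spectrum in $\operatorname{supp}\chi$, we first claim that
$$\|e^{-it\omega}g\|_{\rm ls}+\|e^{-it\omega}g\|_{L^4L^4}+(\lambda\log\lambda)^{-1/2}\|e^{-it\omega}g\|_{\max}\lesssim\|g\|_2 .\tag{4.2}$$
Since $e\cdot\nabla\omega\gtrsim\lambda$ on $\operatorname{supp}\chi$, the first bound follows from Plancherel's theorem and the change of variable $\xi\cdot e\mapsto\omega$.

Next, $\lambda^{-2}\omega(\lambda\xi)\to|\xi|^2$ smoothly on annuli. By stationary phase, the kernel $\mathcal K$ of $e^{-it\omega}$, smoothly localized to frequencies comparable to $\lambda$, satisfies
$$|\mathcal K(t,x)|\lesssim\lambda^2\langle\lambda^2t\rangle^{-1},\qquad|\mathcal K(t,x)|\lesssim\kappa_\lambda(x)\quad\text{if }|x|\ge C\lambda|t| .$$
The first estimate gives the $L^4$ bound by the usual $TT^*$ argument. Together they give
$$\sup_{|t|\le1}|\mathcal K|\lesssim\lambda^2\langle\lambda x\rangle^{-1}\mathbf 1_{|x|\le C\lambda}+\kappa_\lambda(x).$$
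So $\|\mathcal K\|_{L^1_{e_j}L^\infty}\lesssim\lambda\log\lambda$, and $TT^*$ gives the maximal bound. This proves (4.2), which handles $U(0)$ and, by Minkowski's inequality, $F$.

For $\Xi$ we use the decomposition of Christ and Kiselev [CK]. Normalize $\|\Xi\|_{\rm ls^*}=1$. For an interval $I$, put
$$c(I)=\|\mathbf 1_I\Xi\|_{\rm ls^*}^2,\qquad g_I=\int_Ie^{i\tau\omega}\chi(D)\Xi\,d\tau .$$
By duality from (4.2), $\|g_I\|_2^2\lesssim c(I)$. The function $c$ is continuous in the endpoints, and it is superadditive by Minkowski's inequality.

Split $[0,T]$ into two intervals, and repeat this $n$ times. The Duhamel integral is then $\sum_{j\le n}U_j$ plus a remainder. On a right-hand interval of generation $j$, $U_j=e^{-it\omega}g_I$, where $I$ is its left sibling. On left-hand intervals, $U_j=0$. The remainder is the Duhamel integral started at the left endpoint of the generation-$n$ interval containing $t$.

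For the $L^4$ bound, split each interval so that the two parts have equal $c$. Then $c(I)\le2^{-j}$ in generation $j$, so $\|U_j\|_{L^4L^4}^4\lesssim2^{-j}$. The remainder tends to zero in $L^\infty L^2$, and we sum over $j$.

For the maximal bound, split at midpoints and take $2^n=\lambda^2$. Summing squares over intervals gives $\|U_j\|_{\max}^2\lesssim\lambda\log\lambda$. By (4.2) and (4.1), the squared norm of the remainder is at most
$$C\lambda\log\lambda\sum_I|I|\,\|\chi(D)\Xi\|_{L^2(I;L^2)}^2\lesssim\lambda\log\lambda .$$
The total is $\lesssim\lambda^{1/2}(\log\lambda)^{3/2}\lesssim\lambda^{2/3}$. ∎

## 5. The linear equation on a moving surface

Let $Z$ be a solution on $[0,T]$, $T\le1$, with $E(Z(t))\le E_0$ for almost every $t$. By Lemma 3.1(a) and continuity, $\|Z(t)\|_{\mathcal H^0}\lesssim1$ for every $t$. Fix $Q$ and write
$$q=q_\lambda,\qquad R=r[q],\qquad S=\sigma[q]=-R\Delta .$$
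We have $\|q\|_\infty\lesssim\min(\log\lambda,\log2A)$. In particular, $\|R\|_{L^2\to L^2}\le\frac12$ when $\lambda$ is large in terms of $E_0$.

Put
$$Y_\lambda=1+\max_{\mu<\lambda}\mu^{1/6}\|p_\mu\|_{\max},\qquad Y_1=1 .$$
This is finite by (4.1).

**Lemma 5.1.** *We have $\|q\|_{\max}\lesssim Y_\lambda$. If $Z'$ is another such solution, possibly zero, then*
$$\|(\sigma[q]-\sigma[q'])w\|_{\rm ls^*}\lesssim(Y_\lambda+Y_\lambda')\|q-q'\|_{\max}\|w\|_{\rm ls}.$$

*Proof.* Since $\|p_\mu\|_\infty\lesssim1$, we have $\|p_\mu\|_{L^{2n}_{e_j}L^\infty}\lesssim(\mu^{-1/6}Y_\lambda)^{1/n}$ for $\mu<\lambda$ and $n\ge1$. Summing in $\mu$ gives $\||q|^n\|_{\max}\le C_nY_\lambda$.

The kernel of $\sigma$ is even in $q$, so its $q$-gradient vanishes at $0$. By (2.2),
$$|(\sigma[q]-\sigma[q'])w|\lesssim\lambda\,|q-q'|\,\big(|q|\langle q\rangle^C+|q'|\langle q'\rangle^C\big)\,(\kappa_\lambda*|w|).$$
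Estimate the three functions on the right in $L_e^2L^\infty$, $L_e^2L^\infty$ and $L_e^\infty L^2$. ∎

**Proposition 5.2.** *There is $\lambda_0=\lambda_0(E_0,\gamma)$ such that the following holds for $\lambda\ge\lambda_0$. Let $W=(v,w)\in C([0,T];L^2)$ have spectrum in the support of $Q$ and solve*
$$v_t=-\Delta w-Sw+F_1+\Xi,\qquad w_t=\Delta v+\gamma(\Delta w+Sw-\Xi)+F_2 .\tag{5.1}$$
*Put*
$$\mathcal R=\|W(0)\|_2+\|F\|_{L^1L^2}+\|\Xi\|_{\rm ls^*}+\int_0^TA^2\|W\|_4\,dt .$$
*Then*
$$\|W\|_{L^\infty L^2}+\|W\|_{\rm ls}\lesssim\mathcal R,\qquad\|W\|_{L^4L^4}+\lambda^{-2/3}\|W\|_{\max}\lesssim Y_\lambda^2\,\mathcal R .\tag{5.2}$$

*Proof for $\gamma=0$.* **Energy.** The quantity $\mathcal E=\|W\|_2^2-\operatorname{Re}\langle Rw,w\rangle$ lies between $\frac12\|W\|_2^2$ and $\frac32\|W\|_2^2$. Using $S=-R\Delta$, we compute
$$\begin{aligned}\frac{d\mathcal E}{dt}={}&2\operatorname{Re}\langle w,(S-S^*)v\rangle+\operatorname{Re}\langle w,(R-R^*)\Delta v\rangle-\operatorname{Re}\langle R_tw,w\rangle\\&+2\operatorname{Re}\langle F_1+\Xi,v\rangle+\operatorname{Re}\langle F_2,(2-R-R^*)w\rangle .\end{aligned}\tag{5.3}$$
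Here $R_t=q_t\cdot(\partial_qr)[q]$ and $q_t=P_{\le\lambda/2}\nabla h$. By Lemma 2.1, the first line is bounded by
$$CL^C\big(\|\nabla p\|_{\alpha_1}+\|h\|_{\alpha_1}\big)\|W\|_{\alpha_2}\|W\|_2 .\tag{5.4}$$
Take $\alpha_1=\alpha_2=4$. Since $\|h\|_4\lessapprox A$, this is $\lesssim A^2\|W\|_4\|W\|_2$. With $X=\|W\|_{L^\infty L^2}+\|W\|_{\rm ls}$, we obtain
$$\|W\|_{L^\infty L^2}^2\lesssim\mathcal RX .\tag{5.5}$$

**Local smoothing.** Choose coordinates with $e=e_1$. Fix a real Schwartz function $\zeta$ with $\int\zeta^2=1$, $\zeta(0)\ne0$, and spectrum in $[-\frac1{100},\frac1{100}]$. For $x_0\in\mathbb R$, let
$$m(x_1)=\int_{-\infty}^{\lambda(x_1-x_0)}\zeta^2 .$$
Integration by parts gives
$$\begin{aligned}-\frac d{dt}\operatorname{Im}\langle mw,v\rangle={}&\int m'\operatorname{Im}(\overline W\cdot\partial_1W)+\operatorname{Im}\langle mw,Sw\rangle\\&-\operatorname{Im}\langle mF_2,v\rangle-\operatorname{Im}\langle mw,F_1+\Xi\rangle .\end{aligned}\tag{5.6}$$
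The function $\zeta(\lambda(x_1-x_0))W$ has spectrum in $\xi_1\ge\lambda/5$. So the first term on the right is at least $\frac\lambda5\int m'|W|^2$.

By frequency localization, $g(x_1)=\|W(x_1)\|^2_{L^2_{t,x_2}}$ satisfies $g\lesssim\lambda\langle\lambda\,\cdot\rangle^{-2}*g$. Hence $\sup g$ is controlled by averages of $g$ over intervals of length $c/\lambda$, and
$$\|W\|_{\rm ls}^2\lesssim\lambda\sup_{x_0}\int_0^T\!\!\int m'|W|^2 .$$

For the second term of (5.6), write
$$2i\operatorname{Im}\langle mw,Sw\rangle=\langle(S^*-S)mw,w\rangle+\langle[S,m]w,w\rangle .$$
The first summand is $\lesssim A^2\|w\|_4\|w\|_2$ by Lemma 2.1. For the second, use (2.2), the Cauchy–Schwarz inequality in $(t,x_2)$, and $\int|m(x_1-y_1)-m(x_1)|\,dx_1=|y_1|$. This gives
$$\int_0^T|\langle[S,m]w,w\rangle|\,dt\lesssim(\log\lambda)^C\lambda\,\|w\|_{L^\infty_eL^2}^2\int\kappa_\lambda(y)|y|\,dy\lesssim\frac{(\log\lambda)^C}\lambda\|w\|_{\rm ls}^2 .$$
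For $\lambda\ge\lambda_0$ this term can be absorbed. Integrating (5.6) and using (5.5), we find $X^2\lesssim\mathcal RX$. This is the first bound in (5.2).

**Strichartz and maximal bounds.** On the spectrum of $W$, we have $|\xi|^2-\sigma(0,\xi)=|\xi|^2\theta^2$. So $U^\pm=v\pm i\theta(D)w$ satisfies
$$U_t^\pm\pm i\omega(D)U^\pm=\chi(D)\big(F_1\pm i\theta(D)F_2+\Xi-(S-\sigma[0])w\big).$$
Lemma 5.1 gives $\|(S-\sigma[0])w\|_{\rm ls^*}\lesssim Y_\lambda^2\mathcal R$. Lemma 4.1 completes the proof.

*Proof for $\gamma>0$.* The eigenvalues of $\left(\begin{smallmatrix}0&1\\-1&-\gamma\end{smallmatrix}\right)$ have negative real part. So the second-order part of (5.1) generates a semigroup of norm $\lesssim e^{-c\lambda^2t}$ at frequency $\lambda$. By Duhamel's formula and (4.1),
$$\|W\|_{L^\infty L^2}+\lambda\|W\|_{L^2L^2}\lesssim\mathcal R+(\log\lambda)^C\|w\|_{L^2L^2}.$$
The last term is absorbed for $\lambda\ge\lambda_0$. Bernstein's inequality and interpolation then bound $\|W\|_{\rm ls}$ and $\|W\|_{L^4L^4}$. Finally, by Bernstein's inequality and (5.1),
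$$\|W\|_{\max}^2\lesssim\lambda\Big(\|W(0)\|_2^2+\int_0^T\|W\|_2\|W_t\|_2\,dt\Big)\lesssim\lambda\mathcal R^2 .\qquad∎$$

## 6. A priori estimates

**Proposition 6.1.** *Let $s\ge0$. There is $T_0=T_0(E_0,\gamma,s)>0$ such that solutions $Z,Z'$ on $[0,T]$, $T\le T_0$, with energy at most $E_0$ almost everywhere, satisfy:*

(a) *$\|Z\|_{L^4\mathcal B^0}\lesssim1$;*

(b) *$\|Z\|_{L^\infty\mathcal H^s}\lesssim1+\|Z(0)\|_{\mathcal H^s}$, if $Z$ is smooth;*

(c) *$\|Z-Z'\|_{L^\infty\mathcal H^0\cap L^4\mathcal B^0}\lesssim\|Z(0)-Z'(0)\|_{\mathcal H^0}$.*

*Proof.* Below, $Q$ ranges over frequencies $\lambda\ge\lambda_0$. The lower frequencies of $Z$ are bounded by the energy. The pair $W_Q=(-\Delta Q\eta,Qu)$ solves (5.1) with
$$F_1=-\rho_Q,\qquad F_2=\gamma\rho_Q-Q(\eta+N),\qquad\Xi=0 .\tag{6.1}$$
Let $\mathcal R_Q$ be the corresponding quantity in Proposition 5.2. We use Minkowski's inequality in the forms $L^1_t\ell^2\subset\ell^2L^1_t$ and $\ell^2L^4_t\subset L^4_t\ell^2$.

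(a) Assume first that $\int_0^TA^3\,dt\le1$. Proposition 3.2(a) then gives $\|\mathcal R_Q\|_{\ell^2}\lesssim1$. By (4.1) and (5.2) respectively,
$$\|p_\lambda\|_{\max}\lesssim\lambda^{-1/2}+T\lambda^{3/2},\qquad\|p_\lambda\|_{\max}\lesssim\lambda^{-1/3}Y_\lambda^2 .$$
For $\lambda<\lambda_0$, the second bound follows from the first. Since
$$\min(\varepsilon\lambda^{3/2},\lambda^{-1/3})\le\varepsilon^{1/11}\lambda^{-1/6},\tag{6.2}$$
we conclude that
$$\lambda^{1/6}\|p_\lambda\|_{\max}\le C+CT^{1/11}Y_\lambda^2 .$$
The quantity $Y_\lambda$ involves only frequencies below $\lambda$. If $CT_0^{1/11}(C+2)^2\le1$, induction on $\lambda$ gives $Y_\lambda\le C+2$ for every $\lambda$. Then (5.2) yields
$$\sup_\lambda Y_\lambda+\big\|\|W_Q\|_{\rm ls}\big\|_{\ell^2}+\|A\|_{L^4(0,T)}\lesssim1 .\tag{6.3}$$
In particular, $\int_0^TA^3\le CT^{1/4}\le\frac12$ if $T_0$ is small. The integral is continuous in $T$ and vanishes at $T=0$, so a continuity argument removes the initial assumption. Thus (6.3) always holds.

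(b) Let
$$X=1+\big\|\lambda^s\|W_Q\|_{L^\infty L^2\cap L^4L^4}\big\|_{\ell^2}.$$
This is finite, and it controls $\|Z\|_{L^\infty\mathcal H^s}$ and $\|A_s\|_{L^4}$. By (5.2), (6.3) and Proposition 3.2(a),
$$X\lesssim1+\|Z(0)\|_{\mathcal H^s}+\int_0^T\big(A^2A_s+\|\eta\|_{H^s}\big)dt\lesssim1+\|Z(0)\|_{\mathcal H^s}+T^{1/4}X .$$
The last term is absorbed when $T_0$ is small.

(c) Use the notation of Proposition 3.2(b), and put
$$d_0=\|\delta Z(0)\|_{\mathcal H^0},\qquad X=\|\delta Z\|_{L^\infty\mathcal H^0\cap L^4\mathcal B^0},\qquad Y=\sum_\mu\|\delta p_\mu\|_{\max}.$$
By (6.3), $Y$ is finite and $\|d\|_{L^4}\lesssim X$. Set $\mathcal R_*=d_0+T^{1/8}X+Y$.

The difference $\delta W_Q$ solves (5.1) with forcing $\delta F$ and $\Xi=-(S-S')Qu'$. Lemma 5.1 and (6.3) bound the $\ell^2$ sum of $\|\Xi\|_{\rm ls^*}$ by $CY$. By Proposition 3.2(b), the other time integrals in $\mathcal R$ have $\ell^2$ sum at most
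$$C\int_0^TA^{5/2}d\,dt\lesssim T^{1/8}X .$$
For frequencies below $\lambda_0$, integrating (1.1) directly gives the bound $C(d_0+T^{1/8}X)$. Hence (5.2) gives $X\lesssim\mathcal R_*$.

Next, $\|\delta h\|_{L^1L^2}\lesssim T^{3/4}X$. So (4.1) and (5.2) give
$$\|\delta p_\lambda\|_{\max}\lesssim\lambda^{-1/2}d_0+\min(T^{3/4}\lambda^{3/2},\lambda^{-1/3})\,\mathcal R_* .$$
Summing with (6.2), we get $Y\lesssim d_0+T^{3/44}\mathcal R_*$. Therefore $\mathcal R_*\lesssim d_0+T^{3/44}\mathcal R_*$. For small $T_0$ this proves $X\lesssim d_0$. ∎

## 7. Proof of the theorem

### Local smooth solutions

Let $Z_0$ be smooth, write (1.1) as $Z_t=\mathbf F(Z)$, and let $J=P_{\le n}$. Consider
$$Z_t=J\mathbf F(Z),\qquad Z(0)=JZ_0 .$$
By Proposition 3.2(b), this is a locally Lipschitz ODE on the subspace of $\mathcal H^0$ with spectrum in $|\xi|\le2n$.

Suppose that $\|Z\|_{\mathcal H^2}\le K$ on $[0,t]$. The pairs $W_Q$ satisfy (5.1) and (6.1), with $J$ applied to the right-hand sides. For $\gamma=0$, identity (5.3) holds with $v$ and $F_2$ replaced on its right-hand side by $Jv$ and $JF_2$. For $\gamma>0$ there is the additional term
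$$\gamma\operatorname{Re}\langle J(\Delta w+Sw),(2-R-R^*)w\rangle .$$
This term is at most
$$-c\lambda^2\|J^{1/2}w\|_2^2+C_K\lambda\|J^{1/2}w\|_2\|w\|_2+C_K\|w\|_2^2\le C_K'\|w\|_2^2 .$$

Now use (5.4) with $(\alpha_1,\alpha_2)=(\infty,2)$. For $\lambda$ large in terms of $K$,
$$\|W_Q(t)\|_2\le2\|W_Q(0)\|_2+C_K\int_0^t\big(\|W_Q\|_2+\|F\|_2\big)d\tau .$$
Sum using Proposition 3.2(c), and integrate the equation directly at low frequencies. For every $s\ge2$,
$$\|Z(t)\|_{\mathcal H^s}\le C_s\|Z_0\|_{\mathcal H^s}+C_{K,s}\int_0^t(1+\|Z\|_{\mathcal H^s})\,d\tau .$$
Both constants are independent of $n$, and $C_s$ is independent of $K$. Take $K=2C_2\|Z_0\|_{\mathcal H^2}+1$. The case $s=2$ gives a lifespan depending only on $\|Z_0\|_{\mathcal H^2}$. On that interval, Gronwall's inequality bounds the approximations in every $\mathcal H^s$, and the equation bounds their time derivatives.

A subsequence converges locally uniformly with all spatial derivatives, and weakly in each $\mathcal H^s$ at each time. The slopes converge boundedly and pointwise, so we may pass to weak limits in (3.2). This identifies the limit of $(\nabla\psi,h)$. By Proposition 3.2(c), that convergence is locally uniform in $x$, so $N$ converges too. The limit solves (1.1) and is continuous in every $\mathcal H^s$. By the equation it is also smooth in time.

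### Global smooth solutions

By Lemma 3.1, the energy of a smooth solution stays below some $E_0=C(M)$. Iterating Proposition 6.1(b) gives
$$\|Z(t)\|_{\mathcal H^s}\le Ce^{Ct}(1+\|Z_0\|_{\mathcal H^s}).\tag{7.1}$$
The lifespan depends only on the $\mathcal H^2$ norm, so the solution is global.

### Data in the energy space

By Lemma 3.1(a), every solution has essentially bounded energy on compact time intervals. Proposition 6.1(c) therefore gives uniqueness.

For $Z_0\in\mathcal H^0$ and dyadic $n$, let $Z^n$ be the global smooth solution with data $P_{\le n}Z_0$. All these solutions have energy at most $E_0=C(M)$. By Proposition 6.1(c), they converge in $C\mathcal H^0\cap L^4\mathcal B^0$ on every compact interval. By Proposition 3.2(b), $h$ and $N$ converge in $L^1L^2$. So the limit $Z$ is a global solution.

Along a subsequence, $Z^n(t)\to Z(t)$ in $\mathcal H^0\cap\mathcal B^0$ for almost every $t$. At these times $E(Z(t))\le E_0$, and $E(Z(t))$ is independent of $t$ if $\gamma=0$. Statement 1 now follows from Lemma 3.1(a) and Proposition 6.1(a). Statement 2 follows by iterating Proposition 6.1(c).

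### Higher regularity

We use the Bona–Smith argument [BS]. Let $Z_0\in\mathcal H^s$ with $s>0$, and put
$$c_n=n^{-1}\big(1+\|P_{\le4n}Z_0\|_{\mathcal H^{s+1}}\big).$$
This dyadic sequence lies in $\ell^2$ and depends continuously in $\ell^2$ on $Z_0\in\mathcal H^s$. On $[0,T]$, statement 2 and (7.1) give
$$\|Z^{2n}-Z^n\|_{\mathcal H^0}\le C_Tn^{-s}c_n,\qquad\|Z^{2n}-Z^n\|_{\mathcal H^{s+1}}\le C_Tnc_n .$$
Thus $\|P_\lambda(Z^{2n}-Z^n)\|_{\mathcal H^s}\le C_Tc_n\min((\lambda/n)^s,n/\lambda)$. Young's inequality for sequences yields
$$\sup_{t\le T}\|Z-Z^n\|_{\mathcal H^s}\le C_T\Big(\sum_{k\ge n}c_k^2\Big)^{1/2}.$$
The right-hand side tends to zero uniformly for $Z_0$ in compact subsets of $\mathcal H^s$. Each map $Z_0\mapsto Z^n$ is continuous into $C([0,T];\mathcal H^s)$, by interpolation between statement 2 and (7.1). Hence so is $Z_0\mapsto Z$, and (7.1) passes to the limit. This proves statement 3. ∎
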